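# Constant-congestion routing in general digraphs with polylogarithmic loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every digraph, any $k/\operatorname{polylog}k$ prescribed pairs of distinct vertices from a well-linked set of size $k$ can be joined by paths with constant congestion, in randomized polynomial time. The construction gives a polylogarithmic approximation with constant congestion for disjoint paths with symmetric demands in general digraphs. This was previously known only for planar and minor-free digraphs. It also determines, up to polylogarithmic factors, the strong connectivity that forces constant-congestion linkages, the directed treewidth that forces constant-congestion brambles, and the constant-congestion Erdős–Pósa function for directed cycles.

## 1. Introduction

The *congestion* of a family of subgraphs is the largest number of members that contain a common vertex. Joining $p$ prescribed pairs in a digraph with congestion $c$ is NP-complete for all fixed $p\ge 3c-1$ [BCH+]. The main positive results route the paths through a structure forced by large directed treewidth, denoted $\operatorname{dtw}$. Campos, Costa, Lopes and Sau [CCLS] showed how to reach such a structure from the terminals. We ask how large the structure can be made.

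### Previous results

In undirected graphs, treewidth $k$ gives a constant-congestion routing structure of size $k/\operatorname{polylog}k$ [Chu, CL, CE13]. In general digraphs all previous bounds lose polynomial factors or more.

**Symmetric demands.** We are given $k$ pairs $s_i,t_i$. A pair is *routed* by an $s_i$–$t_i$ path together with a $t_i$–$s_i$ path. Let OPT be the largest number of pairs that can be routed so that paths of different pairs are disjoint.

Chekuri and Ene [CE15] proposed seeking a polylogarithmic approximation with constant congestion, and obtained one for a fractional variant. Chekuri, Ene and Pilipczuk [CEP] solved the planar case, and Carpenter, Salmasi and Sidiropoulos [CSS] the minor-free case. The general case remained open; see [MMPRS]. Without symmetry, the problem is hard to approximate within $n^{\Omega(1/c)}$ at congestion $c$ [CGKT].

**Highly connected digraphs.** Edwards, Muzi and Wollan [EMW] proved that sufficiently high strong connectivity allows any $p$ pairs to be joined with congestion 2. Polynomial bounds on the connectivity are due to Lopes and Sau [LS] for congestion 8, and to Campos, Lopes, Nogueira and Sau [CLNS] for congestion 2. Both rest on the bramble constructions below.

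**Brambles.** A bramble is a family of strongly connected subgraphs, any two of which intersect or are joined by arcs in both directions. Let $f_c(p)$ be the least directed treewidth that forces a bramble with $p$ members and congestion at most $c$. Masařík, Pilipczuk, Rzążewski and Sorge [MPRS] proved $f_8(p)=O(p^{48}\log^{13}p)$. The paper [CLNS] proves $f_2(p)=O(p^{96}\log^{23}p)$ and asks to close the gap to the quadratic lower bound. A polynomial directed grid theorem, with exponent about $2\cdot10^7$, was recently announced [CILNS].

**Cycles.** A digraph without $p$ cycles of congestion 4 has a feedback vertex set of size $O(p^4)$. For congestion 2 the bound is $O(p^6)$ [MMPRS].

### New results

Let $\kappa(A,B)$ be the maximum number of vertex-disjoint paths from $A$ to $B$. For a positive integer $q$, call $X$ **$q$-linked** if
$$\kappa(A,B)\ge \min(|A|,|B|)/q\qquad\text{for all }A,B\subseteq X.$$

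Call a vertex set $Y$ a **crossbar** if the following holds for $\mu\in\{1,2\}$. Take any list of pairs $(s_i,t_i)$ in $Y$ in which each vertex is a source at most $\mu$ times and a sink at most $\mu$ times. Then there are $s_i$–$t_i$ paths with congestion at most $6+\mu$.

**Theorem 1.** There is an absolute constant $a$ with the following property. Let $X$ be a $q$-linked set of size $k\geq2$ in a digraph $G$, and suppose that
$$h:=\left\lfloor \frac{k}{(2q\log k)^a}\right\rfloor\ge1 .$$
Then $G$ has a crossbar $Y$ with $|Y|\ge 2h$ such that $\kappa(X',Y')\ge h$ and $\kappa(Y',X')\ge h$ for all $X'\subseteq X$ and $Y'\subseteq Y$ with $|X'|\ge|X|/8$ and $|Y'|\ge|Y|/8$. The crossbar, and the paths for any given list of pairs, can be found in randomized polynomial time.

**Theorem 2.** The following hold for all digraphs.

1. Given $k$ symmetric demand pairs, one can route $\mathrm{OPT}/\operatorname{polylog}k$ of them with congestion 11 in randomized polynomial time.
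2. In a 1-linked set of size $p\operatorname{polylog}p$, any $p$ pairs with distinct sources and distinct sinks can be joined with congestion 9, in randomized polynomial time. In particular, this holds for any such pairs in a $(p\operatorname{polylog}p)$-strongly connected digraph.
3. $f_8(p)\le p^2\operatorname{polylog}p$.
4. Every digraph has $p$ cycles with congestion 7, or a feedback vertex set of size $p\operatorname{polylog}p$.

Parts 2–4 are optimal up to the polylogarithmic factors, even if a larger constant congestion is allowed. For parts 2 and 4, linear lower bounds are immediate. For part 3, a bidirected cubic expander on $n$ vertices has directed treewidth $\Omega(n)$, while a family of constant congestion in it has only $O(n)$ touching pairs.

We do not reach congestion 2, and do not improve the known bounds for that case.

### Method

We first pass to an Eulerian digraph of polylogarithmic degree, as in [CEP]. The proof then has three steps.

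- **Clusters (Section 3).** We find many disjoint clusters that are well connected when directions are ignored. This adapts the random partition argument of [Chu, CC]. A cluster may be acyclic, so it need not support any useful directed routing.
- **Weaving (Section 4).** We route in two copies of each cluster, one of them reversed. The result is a near-linear number of directed paths, with congestion 4, whose intersection graph has near-linear treewidth. Connections between clusters use a treewidth version of the intersection-graph dichotomy of Reed and Wood [RW].
- **Closing (Section 5).** We turn any such family of paths into a crossbar, using three more units of congestion.

The last two steps contain the main new ideas.

## 2. Tools

Digraphs may have parallel arcs. Paths are directed unless called undirected, and a single vertex is a path. "Disjoint" means vertex-disjoint. A digraph is *Eulerian* if in-degree equals out-degree at every vertex.

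Let $d(U)$ count the arcs with exactly one end in $U$, and let $d^+(U)$ count those leaving $U$. In an Eulerian digraph, $d(U)=2d^+(U)$. For a positive integer $\rho$, call $T$ **$\rho$-expanding** if
$$\min(|T\cap U|,|T\setminus U|)\le \rho\, d(U)\qquad\text{for every vertex set }U.$$
This notion ignores directions and passes to subsets of $T$.

We use max-flow min-cut, integrality of flows, and gammoids: for fixed $B$, the sets $A$ with $\kappa(A,B)=|A|$ are the independent sets of a matroid with rank function $\kappa(\cdot,B)$. The same holds with directions reversed. We also use the following results.

**F1 (cut-matching game [KRV]).** Start with $w$ isolated vertices, with $w$ even. In each round we name a bisection, and an adversary adds a perfect matching across it. There is an efficient randomized strategy such that, with high probability, after $O(\log^2w)$ rounds the whole vertex set is 2-expanding.

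**F2 ([LR, BGHK]).** For a vertex set $B$ in a graph, the minimum of $d(U)/\min(|B\cap U|,|B\setminus U|)$ can be approximated within $O(\log|B|)$ in polynomial time, with a corresponding cut. The treewidth of an $n$-vertex graph can be approximated within $O(\log n)$ in polynomial time, with a corresponding tree decomposition.

**F3 ([CC, Theorem 2.18]).** In a graph of treewidth $w$, one can find in randomized polynomial time a subgraph $I$ of maximum degree $O(\log^3w)$ and a set of $\Omega(w/\operatorname{polylog}w)$ vertices that is *node-well-linked* in $I$. That is, any two disjoint subsets of it of the same size $j$ are joined by $j$ disjoint paths in $I$.

**F4 (confluent flows [CKL+]).** Suppose vertex supplies in a digraph can be routed to a set of $s$ sinks with total flow at most $\eta$ at every vertex. Then one can find in polynomial time a routing with flow at most $(1+\ln s)\eta$ at every vertex, in which each non-sink vertex uses at most one outgoing arc.

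**F5 ([LR, KPRT]).** Let $R$ be $\rho$-expanding in an $n$-vertex Eulerian digraph. One can simultaneously send $1/|R|$ units of flow between every ordered pair of vertices of $R$, with load at most $\rho\operatorname{polylog}n$ on each arc. The flow can be found in polynomial time.

**F6 (local lemma [MT]).** Consider finitely many events determined by independent random variables. Suppose that, for each event, the events sharing a variable with it (itself included) have total probability at most $1/8$. Then some outcome avoids all the events, and resampling finds one in an expected number of steps polynomial in the number of events.

**Lemma 3.** Let $T$ be $\rho$-expanding in an Eulerian digraph of maximum degree $\Delta$. Let $A,B$ be multisets in $T$ of equal size, with multiplicities at most $\mu$. Then $A$ can be matched to $B$ by paths with congestion at most $3\mu\rho\Delta$. In particular, $T$ is $3\rho\Delta$-linked.

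*Proof.* The excess of $A$ over $B$ in a set $U$ is at most
$$\mu\min(|T\cap U|,|T\setminus U|)\le 2\mu\rho\,d^+(U).$$
So there is an integral flow from $A$ to $B$ with arc capacities $2\mu\rho$. Its paths have congestion at most $2\mu\rho\Delta+\mu$. The last assertion follows from Menger's theorem. ∎

**Lemma 4.** Let $B_0,\dots,B_m$ be $\rho$-expanding sets, with union $T$, in a graph of maximum degree $\Delta$. Suppose each $B_i$ with $i\ge1$ is joined to $B_0$ by $t$ edge-disjoint nontrivial undirected paths. Then $T$ is $\lceil (m+1)\rho+3\rho\Delta|T|/t\rceil$-expanding.

*Proof.* Consider a cut with $c$ edges. If $c\ge t/(3\rho\Delta)$, the required inequality is trivial. Otherwise, note that each $B_i$ has all but $\rho c$ of its vertices on one side.

If this side differed for $B_i$ and $B_0$, each of their $t$ paths would use a cut edge or end at one of at most $2\rho c$ exceptional vertices. This gives $t\le c+2\rho c\Delta$, a contradiction. So one side contains at most $(m+1)\rho c$ vertices of $T$. ∎

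## 3. Clusters

Fix $G,X,q,k$ as in Theorem 1. Let $X_0$ be $X$, less one vertex if $k$ is odd, and put $K_0=|X_0|$.

Let $(A,B)$ be a bisection of $X_0$. If $Z$ separates $A\setminus A'$ from $B\setminus B'$, then $|A'|+|B'|+q|Z|\ge|A|$. By max-flow min-cut, $A$ can therefore be matched to $B$ by paths with congestion $q$. The same holds from $B$ to $A$.

Play the game F1 on $X_0$, answering each bisection with the matching from $A$ to $B$. Let $H$ be the union of the paths in both directions over all rounds, with a separate copy of an arc for each use. Then:

- $H$ is Eulerian and strongly connected;
- its maximum degree is $\Delta=O(q\log^2k)$;
- $X_0$ is 2-expanding in $H$.

Paths in $H$ are paths in $G$, so we work in $H$ from now on.

**Conventions.** We work at a scale $K\ge K_0$, and put $\Lambda=\Lambda(K)=2q\log K$. The symbols $\tilde O$ and $\tilde\Omega$ hide powers of $\Lambda$ whose exponents are absolute and independent of $a$. We choose $a$ last, much larger than all these exponents.

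Since $h\ge1$, we have $k\ge2^a$. Hence $K/\Lambda(K)^\gamma$ is increasing for $K\ge K_0$ whenever $\gamma\le a/2$, and $K\ge\Lambda^{a/2}$. Thus every quantity below that is $\tilde\Omega(K)$ exceeds every quantity that is $\tilde O(1)$.

Let $r=\Theta(\log^2K)$ be a number of rounds sufficient for F1 on at most $K$ vertices. Write $\partial S$ for the set of vertices of $S$ that have a neighbour outside $S$.

**Lemma 5.** Let $T_0$ be an $\tilde O(1)$-expanding set of size $K$ in $H$. In expected polynomial time we can find one of the following.

**(a)** An $O(\log^6K)$-expanding set $T'$ of size $2K$ such that $T_0\cup T'$ is $\tilde O(1)$-expanding.

**(b)** Disjoint sets $S_0,\dots,S_{2r}$, called *clusters*, such that:
- $\tilde\Omega(K)\le|\partial S_i|\le2K$ for each $i$;
- $\partial S_i$ is $O(\log^6K)$-expanding in $H[S_i]$;
- $T=T_0\cup\bigcup_i\partial S_i$ is $\tilde O(1)$-expanding in $H$.

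The constant in $O(\log^6K)$ is absolute. It does not depend on the expansion of $T_0$.

*Proof.* Ignore directions. Let $T_0$ be $\rho$-expanding, and put
$$m=2r+2,\qquad \sigma=\frac{K}{32\rho m^3},\qquad \hat d(U)=d(U)+\frac{|U\cap T_0|}{\rho}.$$
Call $U$ *small* if $\hat d(U)\le\sigma$. We maintain a partition of $V(H)$ into small sets, starting with singletons. Let $E$ be the number of edges between different parts. The values of $\hat d$ on the parts sum to $2E+K/\rho$. We show how to reach (a) or (b), or to decrease $E$.

A small set $U$ contains at most $K/2$ vertices of $T_0$, so $d(U)\ge|U\cap T_0|/\rho$. Summing over the parts gives $E\ge K/(2\rho)$.

*Colouring.* Give each part one of $m$ colours, uniformly and independently. Let $e_j$ count the edges between distinct parts of colour $j$. Its mean is $E/m^2$. Each of the $E$ edges shares a part with at most $2\sigma$ of them, so the variance is at most $2\sigma E/m^2$. By Chebyshev's inequality,
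$$\Pr[e_j<E/(2m^2)]\le 8\sigma m^2/E\le 1/(2m).$$
Repeat until $e_j\ge E/(2m^2)$ for all $j$. Choose $m-1$ colours whose classes each contain at most half of $T_0$.

*Processing a colour.* Let $W$ be the union of the parts of a chosen colour $j$. We split $W$ into pieces, starting with the single piece $W$. A piece is *finished* if it is contained in a small set, which can be tested by a minimum cut computation.

Let $S$ be an unfinished piece. Any $U\supseteq S$ that avoids $T_0\setminus S$ contains at most half of $T_0$, and so satisfies $2d(U)\ge\hat d(U)>\sigma$. Hence there are $\lceil\sigma/2\rceil$ edge-disjoint paths from $\partial S$ to $T_0\setminus S$. Choose $B\subseteq\partial S$ containing their first vertices, with $|B|=\min(|\partial S|,2K)$. Note that $|B|\ge\sigma/(2\Delta)$.

Put $L=\ln(1+2K)$ and $\alpha=1/(64Lm^2)$. Apply F2 to $B$ in $H[S]$. There are two outcomes.

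- We certify that $B$ is $O(\alpha^{-1}\log K)=O(\log^6K)$-expanding in $H[S]$. Then the colour *succeeds*, and we stop processing it.
- We find a partition $(S',S'')$ of $S$, with both sides meeting $B$, that has $c\le\alpha\min(|S'\cap B|,|S''\cap B|)$ crossing edges. Then we replace $S$ by $S'$ and $S''$.

If all $m-1$ colours succeed, Lemma 4 applies to $T_0$ and the resulting sets $B$. We obtain (a) if some $B$ has size $2K$, and (b) otherwise.

*Improving the partition.* Suppose instead that all pieces of $W$ become finished. We bound the number of edges cut by the splits. Define
$$\psi(z)=\int_0^z\ln\bigl(1+\min(\xi,2K)\bigr)\,d\xi .$$
In a split, let $x\le y$ be the numbers of edges from the two sides to the outside of $S$. Put $b=\min(x,2K)$. Then $b\ge1$ and $c\le\alpha b$. Since $\psi'$ is nondecreasing,
$$\psi(x+y)-\psi(x)-\psi(y)\ge\int_0^{b/2}\bigl(\psi'(y+\xi)-\psi'(\xi)\bigr)d\xi\ge\frac b2\ln\frac{1+b}{1+b/2}\ge\frac b8 .$$
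Also $\psi'\le L$. So the split decreases the sum of $\psi(d(S))$ over the pieces by at least
$$b/8-2cL\ge b/16\ge c/(16\alpha).$$
Initially this sum is $\psi(d(W))\le LE$. The splits therefore cut at most $16\alpha LE=E/(4m^2)<e_j$ edges in total.

It follows that the pieces have smaller total $\hat d$ than the original parts of colour $j$. Replace each piece by a superset of minimum $\hat d$, which is small. Together with the parts of the other colours, these sets cover $V(H)$.

The function $\hat d$ satisfies
$$\hat d(U\setminus U')+\hat d(U'\setminus U)\le\hat d(U)+\hat d(U').$$
So whenever two sets overlap, we can remove the overlap from one of them without increasing its value. This yields a partition into small sets with smaller total $\hat d$, and hence smaller $E$. ∎

## 4. Weaving

The *intersection graph* of a family of subgraphs has one vertex for each member. Two members are adjacent if they share a vertex.

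**Lemma 6.** In case (b) of Lemma 5, we can find in randomized polynomial time a family $\mathcal P$ of paths in $H$ such that:
- both ends of every path lie in $T$;
- $\mathcal P$ has congestion at most 4;
- the intersection graph of $\mathcal P$ has treewidth $\tilde\Omega(K)$.

*Proof.* The **double** $\hat S_i$ of a cluster is defined as follows. Take two copies of $H[S_i]$, reverse all arcs of the second, and identify the two copies of each vertex of $\partial S_i$.

The double is Eulerian. Vertices outside $\partial S_i$ are already balanced in $H[S_i]$, and at a vertex of $\partial S_i$ the imbalances of the two copies cancel. The double contains $H[S_i]$ and has maximum degree at most $2\Delta$. By Lemma 3, there is $\rho=\tilde O(1)$ such that each $\partial S_i$ is $\rho$-linked in $\hat S_i$, and $T$ is $\rho$-linked in $H$.

Put
$$\beta=\min_i|\partial S_i|,\qquad t=\lfloor\beta/\rho^2\rfloor,\qquad u=\lfloor t/(16r^2)\rfloor,\qquad p=48\rho r^2 .$$
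Let $w$ be the largest even integer less than $u/(24p\rho)$. The numbers $t,u,w$ are all $\tilde\Omega(K)$, and $w\le K$.

For $1\le i\le r$, a **fork of type $i$** consists of two paths with a common first vertex in $\partial S_{2i-1}$, its *centre*. The *left leg* ends in $\partial S_{2i-2}$ and the *right leg* ends in $\partial S_{2i}$. The centre and these two ends are the fork's three *terminals*.

Take at least $\beta/\rho$ disjoint left legs, and then $t$ disjoint right legs starting at some of their first vertices. Both exist because $T$ is $\rho$-linked. This gives a family $\mathcal F_i$ of $t$ forks of type $i$ whose left legs are disjoint and whose right legs are disjoint.

**Step 1: separate the types.** We either prove the lemma at once, or keep at least $u/2$ forks of each type so that forks of different types are disjoint.

Process $j=1,\dots,r$ in order. Let $\mathcal M$ be the forks currently kept of types less than $j$, so $|\mathcal M|\le ru\le t$. Let $\Gamma$ be the intersection graph of $\mathcal M\cup\mathcal F_j$. It has at most $2t$ vertices. Compute a tree decomposition of $\Gamma$ by F2, and put $\tau=u^2/(8rt)=\tilde\Omega(K)$.

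If some bag has more than $\tau$ vertices, then $\Gamma$ has treewidth $\tilde\Omega(K)$. The legs of $\mathcal M$ have congestion at most 2, and so do those of $\mathcal F_j$. The intersection graph of all these legs has $\Gamma$ as a minor. So they form the required family.

Otherwise, delete at most $2t/u$ bags so that every remaining component of $\Gamma$ has at most $u$ vertices. To do this, repeatedly take a deepest node whose subtree contains more than $u$ remaining vertices, delete its bag, and set that subtree aside. At most $2t\tau/u=u/(4r)$ forks are deleted.

Greedily combine components into groups, each containing between $u$ and $2u$ forks of $\mathcal F_j$. There are at least $t/(4u)$ groups. So one group contains at most $4ru^2/t\le u/(4r)$ forks of $\mathcal M$. Keep $u$ forks of type $j$ from this group. Discard the forks of $\mathcal M$ that lie in this group or in a deleted bag.

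Each step discards at most $u/(2r)$ earlier forks. Hence at least $u/2$ forks of each type survive.

**Step 2: choose well-spread terminals.** In each $\partial S_i$, fix $p$ disjoint sets $B_i^1,\dots,B_i^p$ of size $\lfloor\beta/p\rfloor$. This size exceeds $2w\rho$. Call $A\subseteq\partial S_i$ *spread* if, in $\hat S_i$,
$$\kappa(A,B_i^j)=\kappa(B_i^j,A)=|A|\qquad\text{for all }j .$$
This says that $A$ is independent in $2p$ gammoids.

We greedily select $w$ surviving forks of each type, so that the selected terminals in each cluster are distinct and form a spread set. At any time a cluster contains at most $2w$ selected terminals. In each gammoid, their span in $\partial S_i$ has rank at most $2w$, so it has at most $2w\rho$ vertices by linkedness.

A fork has its terminals in three different clusters, and forks of one type have distinct terminals. So at most $3\cdot2p\cdot2w\rho<u/2$ forks of any type are unavailable. The greedy selection succeeds.

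*Claim.* If $A,A'$ are subsets of a spread set in $\partial S_i$ and $|A|=|A'|\le w$, then $\kappa(A,A')\ge|A|-\rho w/p$ in $\hat S_i$.

To prove this, let $Z$ be a minimum $A$–$A'$ separator, of size $|A|-g$. In $\hat S_i-Z$, the set $A$ reaches at least $g$ vertices of each $B_i^j$. So it reaches at least $pg$ vertices of $\partial S_i$. Likewise, at least $pg$ vertices of $\partial S_i$ reach $A'$. The set $Z$ separates the former vertices from the latter. Linkedness gives $pg/\rho\le|Z|\le w$, proving the claim.

**Step 3: play the game.** For $1\le i<r$, apply the claim in $\hat S_{2i}$. Join the ends of the right legs of type $i$ to the ends of the left legs of type $i+1$ by disjoint paths. Complete these to a perfect matching between the two types, using at most $\rho w/p$ *fake edges*. This arranges the selected forks into $w$ *chains*, each containing one fork of each type.

Play F1 on the chains. The bisection in round $i$ induces a bisection of the centres in $\partial S_{2i-1}$. Use the claim to join its two sides by disjoint paths in $\hat S_{2i-1}$. Again complete the matching with at most $\rho w/p$ fake edges.

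The game produces a graph on $w$ vertices, with maximum degree at most $r$, whose vertex set is 2-expanding. A separator that leaves two sides of size at most $2w/3$ must have at least $w/(12r)$ vertices. So this graph has treewidth at least $w/(12r)-1$.

Cut every path used in a double at all its vertices in $\partial S_i$. Each piece lies in one copy of the cluster. After reversal if necessary, it is a directed path of $H[S_i]$ with both ends in $T$.

We used at most one family of disjoint paths in each double. So each vertex of $H$ lies on at most two pieces. Let $\mathcal P$ consist of these pieces and the legs of the selected forks. Its congestion is at most 4.

After adding the fake edges, the intersection graph of $\mathcal P$ contains the graph from the game as a minor. There are at most $2r\rho w/p=w/(24r)$ fake edges, and deleting an edge lowers treewidth by at most one. Hence the intersection graph has treewidth at least $w/(24r)-1$. ∎

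## 5. Closing the paths into a crossbar

**Lemma 7.** Let $T$ be an $\tilde O(1)$-expanding set of size $\tilde O(K)$ in $H$, and let $\mathcal P$ be as in Lemma 6. Then $H$ has a crossbar $Y$ of size $\tilde\Omega(K)$ such that $T\cup Y$ is $\tilde O(1)$-expanding. The crossbar and its routings can be found in randomized polynomial time.

*Proof.* Let $T$ be $\rho$-expanding. Put $N=|\mathcal P|$, so that $\tilde\Omega(K)\le N\le4|T|$.

**Step 1: a path that meets every large strong subgraph.** Call a strong component *heavy* if it contains more than half of $T$. We find a path $C$ such that $H-V(C)$ has no heavy component. This is the standard construction of a path meeting a bramble [RW, KK].

Start with any single vertex. Maintain the invariant that the last vertex $z$ of $C$ lies in a heavy component $A$ of $H-(V(C)\setminus\{z\})$. If $H-V(C)$ has a heavy component $A'$, then $A'\subseteq A\setminus\{z\}$. Extend $C$ by a shortest path in $A$ from $z$ to $A'$. This preserves the invariant and lengthens $C$, so the process ends with the required path.

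Every set $U$ disjoint from $C$ satisfies
$$d(U)\ge |U\cap T|/(4\rho).\tag{1}$$
If $|U\cap T|\le3|T|/4$, this follows from expansion. Otherwise, order the strong components of $H[U]$ topologically. None is heavy, so some initial union $U'$ contains between a quarter and three quarters of $T$. Every arc entering $U'$ also enters $U$. Since $H$ is Eulerian, $d(U)\ge d(U')\ge|T|/(4\rho)$.

**Step 2: two forests.** By (1), there is an integral flow that sends one unit from each vertex of $T$ to $C$, with arc capacities $8\rho$. Stop each flow path at its first vertex on $C$. At most $|T|$ vertices of $C$ receive flow.

By F4, there is a forest directed towards roots on $C$ that contains $T$, meets $C$ only at its roots, and has $\tilde O(1)$ vertices of $T$ in each tree. Keep only the paths from $T$ to the roots, and call the result the *in-forest*. Symmetrically, construct an *out-forest* leading from $C$ to $T$.

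Let $T^+$ consist of $T$ and the roots of both forests. A tree with its root in a set $U$ contains a vertex of $U\cap T$ or an arc of the cut. If $U$ contains at most half of $T$, this gives $|U\cap T^+|\le(3\rho+2)d(U)$. So $T^+$ is $(3\rho+2)$-expanding.

Extend each $P\in\mathcal P$ backwards through the out-forest and forwards through the in-forest. We obtain $N$ walks from $C$ to $C$, which we call **excursions**.

**Step 3: return walks.** List the last vertices of the excursions in their order along $C$, with multiplicity, as $u_1,\dots,u_N$. List their first vertices in the same way as $v_1,\dots,v_N$. All multiplicities are $\tilde O(1)$.

By Lemma 3 applied to $T^+$, there is an integer $W=\tilde O(1)$ such that any sublist of the $u_i$ can be matched to any equally long sublist of the $v_i$ with congestion at most $W$.

Put $n=\lfloor N/W\rfloor$. Divide the first $nW$ entries of the two lists into consecutive blocks $U_1,\dots,U_n$ and $V_1,\dots,V_n$, each of length $W$. Match $U_2,\dots,U_n$ to $V_1,\dots,V_{n-1}$ with congestion at most $W$, and give each path weight $1/W$.

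This is a flow with unit vertex capacities in which each of these blocks sends or receives one unit. By integrality, there is a family $\mathcal L$ of $n-1$ disjoint paths. One starts in each of $U_2,\dots,U_n$, and one ends in each of $V_1,\dots,V_{n-1}$.

Suppose $P\in\mathcal L$ runs from $U_{i+1}$ to $V_{j-1}$. Pair the entries of $U_i$ with those of $V_j$. Join each pair by going forwards along $C$ to the start of $P$, along $P$, and then forwards along $C$. Call these walks **returns**.

The initial and final portions of a return each stay within two consecutive blocks. So together these portions use each arc of $C$ at most $4W$ times.

Fewer than $2W$ entries of each list remain unused. Match them by new *dummy arcs*, directed from the $u_i$ to the $v_j$.

**Step 4: a small Eulerian digraph.** Apply F3 to the intersection graph of $\mathcal P$. We obtain a subgraph $I$ with $\tilde O(K)$ edges, and a subfamily $\mathcal Y\subseteq\mathcal P$ of size $\tilde\Omega(K)$ that is node-well-linked in $I$.

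*Mark* the following vertices of $H$:
- all vertices of $T^+$;
- all branching vertices of the two forests;
- for each edge of $I$, one common vertex of the corresponding two paths.

There are $\tilde O(K)$ marked vertices. Cut $C$, the forests, and the paths of $\mathcal P$ and $\mathcal L$ at all marked vertices. Call the resulting paths between marked vertices *segments*. The forests meet $C$ only at marked vertices. Therefore:

$$\begin{aligned}&\text{an unmarked vertex outside }C\text{ lies on at most }4+1+2=7\text{ segments;}\\&\text{an unmarked vertex of }C\text{ lies on at most }4+1+1=6\text{ segments.}\end{aligned}\tag{2}$$

Define a digraph $J$ on the marked vertices. It has one arc for each traversal of a segment by an excursion or a return, and it has the dummy arcs. By Steps 2 and 3, $J$ is Eulerian and has maximum degree $\tilde O(1)$.

Let $R\subseteq V(C)$ be the set of last vertices of the excursions that come from $\mathcal Y$. Then $|R|=\tilde\Omega(K)$. We claim that $R$ is 2-expanding in $J$.

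The excursions are arc-disjoint in $J$, so a cut with $c$ arcs splits at most $c$ of them. Excursions adjacent in $I$ share a vertex of $J$. Hence the split excursions separate, in $I$, those lying wholly on one side from those lying wholly on the other. By node-well-linkedness, one side wholly contains at most $c$ excursions from $\mathcal Y$. That side contains at most $2c$ vertices of $R$, proving the claim.

**Step 5: short random paths.** Apply F5 to $R$ in $J$, using a trivial path from each vertex to itself. Each vertex of $R$ sends and receives one unit. The total flow through any vertex is at most some $\lambda=\tilde O(1)$. Put
$$\ell=40\lambda|V(J)|/|R|=\tilde O(1).$$

Call a flow path *bad* if it has more than $\ell$ vertices or uses a dummy arc. The long paths carry at most $|R|/40$ flow. The dummy arcs carry at most $2W\lambda\le|R|/40$.

Call a vertex of $R$ *good* if at most $1/4$ of the flow it sends is bad, and at most $1/4$ of the flow it receives is bad. At least half of $R$ is good.

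For good vertices $u,v$, choose $x\in R$ uniformly. Choose a $u$–$x$ flow path and an $x$–$v$ flow path, with probabilities proportional to their flow. With probability at least $1/2$, neither is bad. Condition on this event and shorten the resulting walk to a path $Q(u,v)$.

This path has at most $2\ell$ vertices and uses no dummy arc. For every vertex $z$ of $J$,
$$\Pr[z\in Q(u,v)]\le 2f_u^+(z)+2f_v^-(z).\tag{3}$$
Here $f_u^+(z)$ is the flow through $z$ sent by $u$, and $f_v^-(z)$ is the flow through $z$ received by $v$. Each of $\sum_uf_u^+(z)$ and $\sum_vf_v^-(z)$ is at most $\lambda$.

**Step 6: the crossbar.** Put $D=\lceil256\ell\lambda\rceil$. Divide the good vertices, in their order along $C$, into consecutive groups of size $2D+1$, discarding any remainder. Let $Y$ be the set of middle vertices of the groups. For $y\in Y$, let $\mathrm{In}(y)$ be the first $D$ vertices of its group and $\mathrm{Out}(y)$ the last $D$.

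Then $|Y|=\tilde\Omega(K)$. Also $T\cup Y\subseteq T^+$ is $\tilde O(1)$-expanding.

Consider pairs $(s_i,t_i)$ in $Y$ with multiplicities at most $\mu\le2$. Independently for each $i$, choose $u\in\mathrm{Out}(s_i)$ and $v\in\mathrm{In}(t_i)$ uniformly, and sample $Q_i=Q(u,v)$. By (3), every vertex $z$ of $J$ satisfies $\sum_j\Pr[z\in Q_j]\le8\lambda/D$. Hence, for each $i$,
$$\sum_{j\ne i}\Pr[Q_i\text{ meets }Q_j]\le2\ell\cdot8\lambda/D\le1/16 .$$
By F6, we can choose the paths $Q_i$ to be pairwise disjoint in $J$.

Replace their arcs by the corresponding segments in $H$. Each segment and each marked vertex is used at most once. Complete route $i$ by adding the subpath of $C$ from $s_i$ to the start of $Q_i$, and the subpath of $C$ from the end of $Q_i$ to $t_i$.

An unmarked vertex of $C$ lies on at most $\mu$ of these added subpaths. A marked vertex lies on at most $2\mu$ of them. By (2), the congestion is at most
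$$\max(7,\;6+\mu,\;1+2\mu)=6+\mu .$$
Finally, shorten the walks to paths. ∎

## 6. Proof of Theorem 1

Apply Lemma 5 to $X_0$. Whenever (a) occurs, apply the lemma again to the new set. The size doubles each time, so (b) occurs after at most $\log|V(G)|$ steps. Then apply Lemmas 6 and 7.

We obtain sets $X_0,\dots,X_j$ of sizes $K_i=2^iK_0$, and a crossbar $X_{j+1}=Y$. For $i\le j$, the set $X_i$ is $O(\log^6K_i)$-expanding with an absolute constant. So the hidden exponents do not grow with $i$. Thus there is an absolute $\gamma$ such that, for all $i\le j$:

- $X_i\cup X_{i+1}$ is $\rho_i$-expanding for some $\rho_i\le\Lambda(K_i)^\gamma$;
- both $X_i$ and $X_{i+1}$ have size at least $K_i/\Lambda(K_i)^\gamma$.

Put $\theta=K_0/(20\Lambda(K_0)^{2\gamma})$. For sufficiently large $a$, we have $|Y|\ge2h$ and $2\Delta h\le\theta$.

Consider a cut with fewer than $\theta$ arcs. Since $K/\Lambda(K)^{2\gamma}$ is increasing, for each $i$ one side contains less than $1/20$ of both $X_i$ and $X_{i+1}$. This side must be the same for consecutive values of $i$. So one side contains less than $1/20$ of both $X_0$ and $Y$.

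Now suppose that a set $Z$ with $|Z|<h$ separates $X'\cap X_0$ from $Y'$ in $H$. Let $U$ be the set reachable from $(X'\cap X_0)\setminus Z$ in $H-Z$. Then
$$d(U)=2d^+(U)\le2\Delta|Z|<\theta .$$
But $U$ contains at least $k/8-1-h\ge K_0/20$ vertices of $X_0$, and its complement contains $Y'$. This is a contradiction. Hence $\kappa(X',Y')\ge h$. The same argument with directions reversed gives $\kappa(Y',X')\ge h$.

The algorithm uses F1 at most twice and F3 once, and each succeeds with high probability. All other steps are deterministic or take expected polynomial time. ∎

## 7. Proof of Theorem 2

We use two further known results.

**F7 (well-linked decomposition [CE15]).** Given $k$ symmetric demand pairs with distinct terminals, one can find in polynomial time disjoint subgraphs $G_i$ and sets $M_i$ of demand pairs with the following properties. The terminals of $M_i$ form a $(\operatorname{polylog}k)$-linked set in $G_i$, and $\sum_i|M_i|\ge\mathrm{OPT}/\operatorname{polylog}k$.

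**F8 ([JRST, Ree]).** A digraph of directed treewidth $w$ has a 1-linked set of size $\Omega(w)$. Also, for every vertex set $T$, one can delete $O(w+1)$ vertices so that each remaining strong component contains at most half of $T$.

**Part 1.** Make the terminals distinct by attaching new terminal vertices with arcs in both directions. Apply F7, and consider one nonempty $M_i$ with terminal set $X$. Define $h$ as in Theorem 1.

If $h=0$, then $|M_i|\le\operatorname{polylog}k$, and we route a single pair in $G_i$. Otherwise, take the crossbar $Y$ in $G_i$ and split it into nearly equal halves $Y_1,Y_2$. Define four gammoids on $M_i$. A set of pairs is independent in them if, respectively, there are disjoint paths:

- from all its $s$-terminals to $Y_1$;
- from $Y_1$ to all its $t$-terminals;
- from all its $t$-terminals to $Y_2$;
- from $Y_2$ to all its $s$-terminals.

Greedily choose a maximal set $M$ that is independent in all four. Every pair is spanned by $M$ in one of the gammoids. So in some gammoid, $M$ spans at least a quarter of the pairs. The corresponding terminals form at least an eighth of $X$, and by Theorem 1 they have rank at least $h$. Hence $|M|\ge h$.

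Join the four families of access paths through the crossbar, with $\mu=1$. This routes $M$ with congestion $4+7=11$. In both cases we route $|M_i|/\operatorname{polylog}k$ pairs in $G_i$. Summing over $i$ proves part 1.

**Part 2.** Let $X$ be 1-linked and large enough that $h\ge2p$. Let $S\subseteq X$ be the set of $p$ sources. By Theorem 1, there are $h$ disjoint $X$–$Y$ paths.

Suppose a set $Z$ with $|Z|<p$ separates $S$ from $Y$. At least $p$ of those paths avoid $Z$. There are $p$ disjoint paths from $S$ to their first vertices, and one of these also avoids $Z$. This is a contradiction.

So there are $p$ disjoint paths from $S$ to $Y$, and likewise from $Y$ to the sinks. Joining them through the crossbar gives congestion $2+7=9$.

In a $k$-strongly connected digraph, every set of $k$ vertices is 1-linked. Choosing such a set that contains all the terminals proves the second assertion.

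**Part 3.** We may assume $p\ge3$. By F8 and Theorem 1, directed treewidth $p^2\operatorname{polylog}p$ gives a crossbar with distinct vertices $y_{ij}=y_{ji}$ for all $1\le i<j\le p$.

For each $i$, request paths that join the vertices $y_{ij}$, $j\ne i$, in a cyclic order. Each of these vertices is a source twice and a sink twice. We obtain $p$ pairwise intersecting closed walks with congestion 8. Any one subgraph occurs at most eight times, so starting with $8p$ in place of $p$ gives $p$ distinct members.

**Part 4.** Let $\nu(G)$ be the largest size of a family of cycles with congestion 7, with repetitions allowed. Assume $\nu(G)>0$.

A crossbar of size $2h$ gives $h$ such cycles: pair its vertices and join each pair in both directions. By F8 and Theorem 1, there is therefore $b=\operatorname{polylog}\nu(G)$ such that every subgraph $G'$ containing a cycle satisfies $\operatorname{dtw}(G')+1\le b\,\nu(G')$.

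Let $T$ be a minimum feedback vertex set. In each round, apply F8 to every strong component that contains a cycle, halving its number of vertices of $T$. The components are disjoint, so one round deletes $O(b\,\nu(G))$ vertices.

After at most $1+\log|T|$ rounds no cycle remains, since every cycle meets $T$. By minimality of $T$,
$$|T|=O\bigl(b\,\nu(G)(1+\log|T|)\bigr).$$
Hence $|T|\le\nu(G)\operatorname{polylog}\nu(G)$. Requiring distinct cycles loses at most a factor of 7. ∎
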